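\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\e{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Two weight inequalities for Cauchy integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ and $\omega$ be positive measures in the complex plane without common atoms. We prove that the Cauchy integral is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if the product of the Poisson integrals of the two measures is bounded and the operator and its transpose are bounded on characteristic functions of squares. Nothing is assumed about supports, doubling or energy. The same conditions are shown to be sufficient for every smooth kernel of order one in the plane, in particular for every smooth Calder\'on--Zygmund kernel on the line. The proof uses Newtonian potentials in $\R^4$ and involves no stopping times.
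\end{abstract}

\maketitle

\section{Introduction}

This paper is about Cauchy integrals that are taken with respect to one measure in the plane and evaluated on another. For a compactly supported complex measure $\mu$ and $\e>0$ put
$$
C^\mu_\e(z)=\int_{|w-z|>\e}\frac{d\mu(w)}{w-z},
$$
and write $C^\mu$ for the integral without truncation. Given locally finite positive measures $\sigma$ and $\omega$, we ask when
\begin{equation}\label{main}
\int |C_\e^{f\sigma}|^2\,d\omega\le N^2\int|f|^2\,d\sigma
\end{equation}
holds for all bounded compactly supported $f$, with $N$ independent of $\e$.

For one continuous measure, $\sigma=\omega$, the answer is the $T1$ theorem of Nazarov, Treil and Volberg \cite{NTV1} and of Tolsa \cite{T}. This is the boundedness under which Melnikov, Poltoratski and Volberg \cite{MPV} proved that the Cauchy transform is injective. For two measures the expected answer goes back to \cite{NTV3,V}: it should be enough to test \eqref{main} and its dual on characteristic functions, provided that the product of the Poisson integrals of $\sigma$ and $\omega$ is bounded.

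For measures on the real line this conjecture of Nazarov, Treil and Volberg was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}. Hyt\"onen \cite{H} extended the result to measures with common atoms. In the plane it has been obtained, to our knowledge, only under additional hypotheses. These are energy conditions \cite{SSU1}, uniformly full dimension of the measures \cite{LW}, or the assumption that one measure lives on a line or a circle \cite{LSSUW}, on a $C^{1,\delta}$ curve \cite{SSU2} or, most recently, on a $C^{1,\mathrm{Dini}}$ curve \cite{LiSSW}.

The obstacle is the phenomenon behind \cite{MPV}: a planar Cauchy integral can vanish on large sets. On the line, the derivative of the Hilbert transform of a positive measure has constant sign off the support, and the known proofs depend on this. In the plane, the Cauchy integral of arc length on a circle is identically zero inside the circle.

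We show that the conjecture nevertheless holds for all pairs of measures in the plane without common atoms, see Theorem \ref{T1}. We place the plane in $\R^4$ and replace dyadic averages of $f$ by the quotient of the Newtonian potentials of $f\sigma$ and $\sigma$. Green's formula then splits the bilinear form of the Cauchy integral exactly into two paraproducts and a term with a divergence free coefficient. This is done in Section \ref{pot}, for measures with smooth densities. In Section \ref{sq} we pass to general measures. These two sections also give a short proof of the theorem of \cite{LSSU,L}.

In Section \ref{other} we prove that the same conditions suffice for all smooth kernels of order one. A special case is a two weight $T1$ theorem for smooth Calder\'on--Zygmund kernels on the line, Corollary \ref{line}.

Several ingredients have a history. Quotients of potentials are Doob's $h$-harmonic functions \cite{D}. Green's formula and Poisson averages were applied to weighted estimates for the Hilbert transform by Treil, Volberg and Zheng \cite{TVZ}. Lemma \ref{LP} is a version of Uchiyama's lemma (see \cite{PTW}), proved with the Bellman function of the Carleson embedding theorem \cite{NTV2}.

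\medskip

We do not treat common atoms. The corresponding question for kernels of order greater than one, such as the Beurling kernel, remains an {\bf open problem}.

\section{Measures with bounded Poisson product}\label{pot}

Throughout, $\sigma$ and $\omega$ are non-zero locally finite positive measures in $\C$, and $\|f\|_\sigma$ is the norm in $L^2(\sigma)$. Area measure is $m_2$. Squares are closed, with sides parallel to the axes. The signs $\lesssim$ and $\asymp$ involve absolute constants only.

Let $N$ be the best constant in \eqref{main}. Let $T$ be the best constant such that
\begin{equation}\label{test}
\int_Q|C_\e^{\chi_Q\sigma}|^2d\omega\le T^2\sigma(Q),\qquad
\int_Q|C_\e^{\chi_Q\omega}|^2d\sigma\le T^2\omega(Q)
\end{equation}
for all squares $Q$ and all $\e>0$. Finally, put
$$
P^\mu(x,t)=\int\frac{t\,d\mu(w)}{|x-w|^2+t^2},\qquad
A^2=\sup_{x\in\C,\ t>0}P^\sigma(x,t)P^\omega(x,t).
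$$
Our main result is the following.

\begin{theorem}\label{T1}
If $\sigma$ and $\omega$ have no common atoms, then $N\asymp A+T$.
\end{theorem}

We identify $\C$ with the plane $\{y=0\}$ in $\R^4=\C\times\C$. For $X=(x,y)$ put $t=|y|$, and let $\Omega=\{t>0\}$. Most of our functions depend only on $(x,t)$, and for those $dX=2\pi t\,dt\,dm_2(x)$. Integrals with no indicated measure are taken with respect to $dX$. The Newtonian potential
$$
U^\mu(X)=\int\frac{d\mu(w)}{|X-w|^2}=\frac{P^\mu(x,t)}t
$$
is harmonic in $\Omega$, and $-\Delta U^\mu=4\pi^2\mu$. We write $U=U^\sigma$ and $V=U^\omega$, so that
\begin{equation}\label{A}
t^2UV\le A^2 .
\end{equation}
The potentials $U$ and $V$ have two elementary properties, which are checked for a single point mass:
\begin{equation}\label{har}
U(x',t')\asymp U(x,t)\quad\text{if}\quad t'\asymp t,\ \ |x-x'|\lesssim t,
\end{equation}
\begin{equation}\label{box}
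\int_0^r\int_{B(x,r)}U(x',t')\,dm_2(x')\,dt'\lesssim r^3U(x,r).
\end{equation}

For compactly supported measures we extend $C^\sigma$ and $-C^\omega$ from $\C$ to $\R^4$ by
$$
a(X)=\int\frac{\overline{w-x}}{|X-w|^2}\,d\sigma(w),\qquad
a^*(X)=\int\frac{\overline{x-z}}{|X-z|^2}\,d\omega(z).
$$
We first prove

\begin{theorem}\label{smooth}
Let $\sigma$ and $\omega$ have densities in $C_0^\infty(\C)$. Suppose that $K>0$ and that for all $X\in\Omega$
\begin{equation}\label{K}
\begin{aligned}
\int\frac{|a(z)-a(X)|^2}{|X-z|^2}\,d\omega(z)&\le K^2U(X),\\
\int\frac{|a^*(w)-a^*(X)|^2}{|X-w|^2}\,d\sigma(w)&\le K^2V(X).
\end{aligned}
\end{equation}
Then for all bounded $f$ and $g$
$$
\Big|\int C^{f\sigma}g\,d\omega\Big|\lesssim (A+K)\|f\|_\sigma\|g\|_\omega .
$$
\end{theorem}

For the rest of this section the hypotheses of Theorem \ref{smooth} are in force. Multiplying \eqref{K} by $t^2$ and letting $t\to\infty$, we get $\|a\|_\omega^2\le K^2\sigma(\C)$ and $\|a^*\|_\sigma^2\le K^2\omega(\C)$. Thus subtracting the mean values from $f$ and $g$ changes the bilinear form by at most $2K\|f\|_\sigma\|g\|_\omega$. We may therefore assume that $\int f\,d\sigma=\int g\,d\omega=0$. Put
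$$
F=U^{f\sigma}/U,\qquad G=U^{g\omega}/V .
$$
As quotients of harmonic functions, they satisfy
\begin{equation}\label{doob}
\dv(U^2\nabla F)=\dv(V^2\nabla G)=0\quad\text{in }\Omega .
\end{equation}

The following rough bounds serve only to justify integration by parts. Constants in $O(\cdot)$ may depend on $\sigma,\omega,f,g$. The functions $F$ and $G$ are bounded, while $U$ and $V$ are bounded below on bounded sets. As $t\to0$, uniformly in $x$,
$$
U,\,V=O(\log(1/t)),\qquad \nabla U,\,\nabla V,\,\nabla F,\,\nabla G,\,\Delta a=O(1/t).
$$
As $X\to\infty$,
\begin{gather*}
U,\,V,\,\nabla F,\,\nabla G=O(|X|^{-2}),\qquad F,\,G=O(|X|^{-1}),\\
\nabla^ja=O(|X|^{-1-j}),\quad j\le2 .
\end{gather*}
Also, $a$ is Lipschitz in $\R^4$. Indeed, the $x$-derivatives can be moved onto the density of $\sigma$, and $|\partial_ta|\le\int2t|X-w|^{-3}d\sigma=O(1)$. The same bounds hold for $a^*$.

We always integrate by parts with the factor
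$$
\chi(X)=\chi_1(t/\delta)\big(1-\chi_1(|X|/R)\big),
$$
where $\chi_1$ is smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We let $\delta\to0$ and then $R\to\infty$. The dot product of complex vectors is bilinear.

\begin{lemma}\label{LP}
Let $H=U^{a\omega}/V$. Then
\begin{equation}\label{lp1}
\int U|\nabla F|^2\le2\pi^2\|f\|_\sigma^2,\qquad \int V|\nabla G|^2\le2\pi^2\|g\|_\omega^2,
\end{equation}
\begin{equation}\label{lp2}
\int |F|^2\,V|\nabla H|^2\le8\pi^2K^2\|f\|_\sigma^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $S$ is smooth and superharmonic in $\Omega$ and that $0\le S\le U^{|f|^2\sigma}$. We claim that
\begin{equation}\label{mass}
\int_\Omega(-\Delta S)\le4\pi^2\|f\|_\sigma^2 .
\end{equation}
A two-dimensional plane is polar in $\R^4$, so $S$ extends to a non-negative superharmonic function in $\R^4$. By the Riesz decomposition,
$$
4\pi^2S(X)\ge\int_\Omega\frac{-\Delta S(X')}{|X-X'|^2}\,dX'
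$$
(see \cite{D} for both facts). Multiply by $|X|^2$, let $X\to\infty$ and use Fatou's lemma to get \eqref{mass}.

If $h$ is harmonic and $D>0$ is smooth, then
\begin{equation}\label{conv}
\Delta\frac{|h|^2}D=2D\Big|\nabla\frac hD\Big|^2-\frac{|h|^2}{D^2}\,\Delta D .
\end{equation}
The function $S=U^{|f|^2\sigma}-|U^{f\sigma}|^2/U$ is non-negative by the Cauchy--Schwarz inequality, and $-\Delta S=2U|\nabla F|^2$. This proves the first inequality in \eqref{lp1}, and the second is symmetric.

Next let
$$
M=U^{|a|^2\omega}-\frac{|U^{a\omega}|^2}V=\min_{\lambda\in\C}\int\frac{|a(z)-\lambda|^2}{|X-z|^2}\,d\omega(z).
$$
Then $-\Delta M=2V|\nabla H|^2$, and $0\le M\le K^2U$ by \eqref{K}. Put $D=U+K^{-2}M$, so that $U\le D\le2U$. The function $S=U^{|f|^2\sigma}-|U^{f\sigma}|^2/D$ is non-negative, and by \eqref{conv}
$$
-\Delta S\ge\frac{|U^{f\sigma}|^2}{D^2}\cdot\frac{2V|\nabla H|^2}{K^2}\ge\frac{|F|^2\,V|\nabla H|^2}{2K^2}.
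$$
Now \eqref{mass} gives \eqref{lp2}.
\end{proof}

Define
$$
\beta=U^{a\omega}-aV=\int\frac{a(z)-a(X)}{|X-z|^2}\,d\omega(z),\qquad Z=V\nabla a+\tfrac12\nabla\beta ,
$$
and, symmetrically, $\beta^*=U^{a^*\sigma}-a^*U$ and $Z^*=U\nabla a^*+\frac12\nabla\beta^*$.

\begin{lemma}\label{para}
In $\Omega$ we have $\dv Z=\frac12V\Delta a$ and $\dv Z^*=\frac12U\Delta a^*$. Moreover,
\begin{equation}\label{parts}
-\frac12\int FG\,V\Delta a=\int(F\nabla G+G\nabla F)\cdot Z,
\end{equation}
\begin{equation}\label{pp}
\Big|\int F\nabla G\cdot Z\Big|+\Big|\int G\nabla F\cdot Z^*\Big|\le10\pi^2K\|f\|_\sigma\|g\|_\omega .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $\dv Z$ follows from $\Delta\beta=-V\Delta a-2\nabla a\cdot\nabla V$, and the one for $\dv Z^*$ is symmetric. Since $a$ is Lipschitz, $\beta=O(1)$ and $Z=O(V)$. At infinity $\beta=O(|X|^{-2})$ and $Z=O(|X|^{-3})$. Hence $\int|FG||Z||\nabla\chi|\to0$, and \eqref{parts} follows.

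Since $H=a+\beta/V$, direct differentiation gives
$$
Z=V\nabla H-\tfrac12V^2\nabla(\beta/V^2).
$$
Using \eqref{doob}, we obtain
\begin{multline*}
\int\chi F\nabla G\cdot Z=\int\chi FV\nabla G\cdot\nabla H\\
+\frac12\int\chi\,\beta\,\nabla F\cdot\nabla G+\frac12\int F\beta\,\nabla G\cdot\nabla\chi .
\end{multline*}
The last integral tends to zero. Indeed, for fixed $R$ the $L^2$ norm of $\nabla\chi$ is bounded uniformly in $\delta$, while $\nabla G\in L^2_{loc}(\R^4)$ by \eqref{lp1}. So the contribution of $\{\delta<t<2\delta\}$ vanishes as $\delta\to0$. The contribution of $\{R<|X|<2R\}$ is $O(R^{-2})$.

By Lemma \ref{LP}, the first integral on the right is at most $4\pi^2K\|f\|_\sigma\|g\|_\omega$ in modulus. By \eqref{K} and the Cauchy--Schwarz inequality, $|\beta|\le K\sqrt{UV}$. Hence the second term is at most $\pi^2K\|f\|_\sigma\|g\|_\omega$. The integral with $Z^*$ is treated in the same way.
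\end{proof}

\begin{lemma}\label{divfree}
Let $Y$ be a measurable vector field such that $|Y|\le UV$ and $\dv Y=0$ in the sense of distributions in $\Omega$. Then
$$
\Big|\int G\nabla F\cdot Y\Big|\lesssim A\|f\|_\sigma\|g\|_\omega .
$$
\end{lemma}

\begin{proof}
Averaging, we may assume that $Y$ is invariant under rotations of the variable $y$. Let $Y_1,Y_2$ be its components along $\C$ and $Y_t$ its radial component in $y$. Then $W=t(Y_1,Y_2,Y_t)$ is divergence free in the half-space $\R^3_+=\{(x,t):t>0\}$, and our integral equals
$$
2\pi\int_{\R^3_+}G\nabla F\cdot W\,dm_2\,dt .
$$
Since $W=O(t\log^2(1/t))$ as $t\to0$, its extension by zero is divergence free in $\R^3$.

For $\theta\in\C$ put $n_\theta=(\theta,1)\in\R^3$, and define
$$
\Phi(x,t)=\frac1\pi\int_{|\theta|<1}\int_0^\infty W(x-s\theta,t-s)\times n_\theta\,ds\,dm_2(\theta).
$$
We have $\curl(W\times n_\theta)=(n_\theta\cdot\nabla)W$. Therefore $\curl\Phi=W$ in the sense of distributions.

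By \eqref{A}, $|W|\le A\sqrt{UV}$. Only $s<t$ contributes to $\Phi$. For $s\le t/2$ we use \eqref{har}. The range $t/2<s<t$ contributes at most a constant times
$$
\frac A{t^2}\int_0^t\int_{B(x,t)}\sqrt{UV}\,dm_2\,dt',
$$
which we estimate by the Cauchy--Schwarz inequality and \eqref{box}. The result is
$$
|\Phi|\lesssim A\,t\sqrt{UV}.
$$
Also $\Phi=O(t^2\log^2(1/t))$ as $t\to0$. These two bounds show that $\int|G||\nabla F||\Phi||\nabla\chi|\,dm_2\,dt\to0$. Hence
$$
\int_{\R^3_+}G\nabla F\cdot W\,dm_2\,dt=\int_{\R^3_+}\Phi\cdot(\nabla G\times\nabla F)\,dm_2\,dt .
$$
The right-hand side is $\lesssim A\int\sqrt{UV}\,|\nabla F||\nabla G|\,dX$, and \eqref{lp1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Put $I=\int C^{f\sigma}g\,d\omega$. Let $\partial=\partial/\partial x$ be the complex derivative and let $e=\frac12(1,-i,0,0)$, so that $e\cdot\nabla=\partial$. We have
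$$
\frac{\overline{w-x}}{|X-w|^2}=-\partial\log|X-w|^2,\qquad \Delta\log|X-w|^2=\frac4{|X-w|^2}.
$$
Consequently $\Delta a=-4\partial U$ and $\Delta a^*=4\partial V$. Representing the first of these kernels as the Newtonian potential of its Laplacian, we also get
$$
\frac1{w-z}=\frac1{\pi^2}\int\frac1{|X-z|^2}\,\partial\frac1{|X-w|^2}\,dX .
$$
The integral of the modulus of the integrand is $\lesssim1/|z-w|$, so Fubini's theorem gives
$$
2\pi^2I=2\int U^{g\omega}\,\partial U^{f\sigma}=2\int UV\,G\,\partial F-\frac12\int FG\,V\Delta a .
$$
Put $Y=Z-Z^*+2UVe$. By \eqref{parts},
\begin{equation}\label{identity}
2\pi^2I=\int F\nabla G\cdot Z+\int G\nabla F\cdot Z^*+\int G\nabla F\cdot Y .
\end{equation}
The first two terms are bounded by \eqref{pp}. By Lemma \ref{para},
$$
\dv Y=-2V\partial U-2U\partial V+2\partial(UV)=0 .
$$
In view of Lemma \ref{divfree}, it remains to show that $|Y|\lesssim UV$.

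Clearly $|\nabla a|\lesssim U$ and $|\nabla a^*|\lesssim V$, so only $\nabla(\beta-\beta^*)$ needs attention. From
$$
\frac1{w-z}-\frac{\overline{w-x}}{|X-w|^2}=\frac{t^2+\overline{(w-x)}(z-x)}{(w-z)|X-w|^2}
$$
and the symmetric identity we find
\begin{equation}\label{three}
\beta-\beta^*=\iint\frac{2i\operatorname{Im}\big[\overline{(w-x)}(z-x)\big]}{w-z}\,\frac{d\sigma(w)\,d\omega(z)}{|X-w|^2|X-z|^2}.
\end{equation}
The first fraction is an affine function of $x$. Its modulus is twice the distance from $x$ to the line through $z$ and $w$. Hence it is at most $2\min(|X-z|,|X-w|)$, and its gradient has length $2$. Differentiating \eqref{three}, we obtain $|\nabla(\beta-\beta^*)|\le10UV$.
\end{proof}

\noindent{\bf Remark.} The measure $a\,d\omega=C^\sigma d\omega$ is the two weight counterpart of the measure $C^\mu d\mu$ in the quadratic identity of \cite{MPV}. As there, the singularity at $z=w$ disappears after symmetrization over three points. This is formula \eqref{three}.

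\section{Testing on squares}\label{sq}

In this section we deduce Theorem \ref{T1}. We use the following consequences of \eqref{A}. For every disc $B=B(x,r)$,
\begin{equation}\label{tail}
\sigma(B)V(x,r)\le2A^2,\quad \omega(B)U(x,r)\le2A^2,\quad \sigma(B)\omega(B)\le4A^2r^2 .
\end{equation}

Given a point $(x,t)$, put $r_j=2^jt$ and $B_j=B(x,r_j)$ for $j\ge0$. Let $E_0=B_0$ and $E_j=B_j\setminus B_{j-1}$, and write $\sigma_j=\sigma(E_j)$, $\omega_j=\omega(E_j)$. Then $U(x,t)\asymp\sum\sigma_jr_j^{-2}$, and similarly for $V$.

\begin{lemma}\label{local}
Let $\sigma$ and $\omega$ have densities in $C_0^\infty(\C)$. Suppose that for every disc $B$
\begin{equation}\label{L}
\int_B|C^{\chi_{2B}\sigma}|^2\,d\omega\le L^2\sigma(17B),
\end{equation}
and that the same holds with $\sigma$ and $\omega$ interchanged. Then \eqref{K} holds with $K\lesssim A+L$.
\end{lemma}

\begin{proof}
The kernel $\kappa(X,w)$ of $a$ satisfies
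\begin{equation}\label{ext}
|\kappa(X,w)|\lesssim|X-w|^{-1},\qquad|\nabla_X\kappa(X,w)|\lesssim|X-w|^{-2}.
\end{equation}
Fix $X$ and let $z\in E_j$. Use the first bound for $w\in B_{j+1}$ and the second for $w\notin B_{j+1}$. This gives
$$
|a(z)-a(X)|\lesssim|C^{\chi_{B_{j+1}}\sigma}(z)|+\sum_{i\le j+1}\frac{\sigma_i}{r_i}+r_j\sum_{i>j+1}\frac{\sigma_i}{r_i^2}.
$$
We square, multiply by $r_j^{-2}$, integrate over $E_j$ with respect to $\omega$ and sum in $j$. The first term contributes
$$
L^2\sum_jr_j^{-2}\sigma(17B_j)\lesssim L^2U(X).
$$
For the other two we expand the squares and use \eqref{tail}:
\begin{align*}
\sum_j\frac{\omega_j}{r_j^2}\Big(\sum_{i\le j+1}\frac{\sigma_i}{r_i}\Big)^2
&\le2\sum_{i\le m}\frac{\sigma_i}{r_ir_m}\,\sigma_m\sum_{j\ge m-1}\frac{\omega_j}{r_j^2}\lesssim A^2U(X),\\
\sum_j\omega_j\Big(\sum_{i>j+1}\frac{\sigma_i}{r_i^2}\Big)^2
&\le2\sum_i\frac{\sigma_i}{r_i^2}\,\omega(B_i)\sum_{m\ge i}\frac{\sigma_m}{r_m^2}\lesssim A^2U(X).
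\end{align*}
The second inequality in \eqref{K} is symmetric.
\end{proof}

\begin{lemma}\label{poisson}
For any $\sigma,\omega$ and $\e>0$ we have $\|P^{|f|\sigma}(\cdot,\e)\|_\omega\lesssim A\|f\|_\sigma$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and \eqref{tail}, for every $\rho>0$
\begin{align*}
\int\Big(\int_{B(z,\rho)}|f|\,d\sigma\Big)^2d\omega(z)
&\le\|f\|_\sigma^2\,\sup_w\sigma(B(w,2\rho))\,\omega(B(w,2\rho))\\
&\lesssim A^2\rho^2\|f\|_\sigma^2 .
\end{align*}
The Poisson kernel at height $\e$ is $\lesssim\sum_{j\ge0}2^{-j}\rho_j^{-1}\chi_{\{|z-w|<\rho_j\}}$, where $\rho_j=2^j\e$. It remains to sum in $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
{\it Sufficiency.} Let $A,T<\infty$. Fix $\e>0$ and bounded functions $f,g$ supported in a square $Q_0$. Replace $\sigma$ and $\omega$ by their restrictions to $Q_0$, which we may assume to be non-zero. This does not increase $A$, and \eqref{test} remains true for squares $Q\subset Q_0$.

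Let $\varphi\lesssim\e^{-2}$ be a smooth probability density supported in $B(0,\e)$, and write $\tilde\mu=\varphi*\mu$. If $|z'-z|\le\e$, then
\begin{equation}\label{S}
|C^{\tilde\mu}(z')-C_\e^\mu(z)|\lesssim P^{|\mu|}(z,\e).
\end{equation}
It is enough to check this for $\mu=\delta_w$. If $|w-z|\le4\e$, both terms on the left are $\lesssim1/\e$. Otherwise we use the bound for the gradient of the kernel.

We have $\varphi*(f\sigma)=\tilde f\tilde\sigma$, where $\tilde f$ is bounded and $\|\tilde f\|_{\tilde\sigma}\le\|f\|_\sigma$ by the Cauchy--Schwarz inequality. Define $\tilde g$ in the same way. By \eqref{S} and Lemma \ref{poisson},
$$
\Big|\int C_\e^{f\sigma}g\,d\omega-\int C^{\tilde f\tilde\sigma}\tilde g\,d\tilde\omega\Big|\lesssim A\|f\|_\sigma\|g\|_\omega .
$$
By Lemma \ref{local} and Theorem \ref{smooth}, it now suffices to show that the pair $\tilde\sigma,\tilde\omega$ satisfies \eqref{A} with a constant $\lesssim A$ and \eqref{L} with $L\lesssim A+T$.

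For $t\ge\e$ we have $U^{\tilde\sigma}(x,t)\lesssim U^\sigma(x,t)$. For $t<\e$ we have $U^{\tilde\sigma}(x,t)\lesssim\log(2\e/t)\,U^\sigma(x,\e)$. The same is true for $\omega$. Since $(t/\e)\log(2\e/t)$ is bounded for $t<\e$, the first claim follows.

To prove \eqref{L}, let $B=B(x,r)$. Suppose first that $r\le\e$, and put $B'=B(x,3\e)$. On $2B$ the densities of $\tilde\sigma$ and $\tilde\omega$ are $\lesssim\sigma(B')/\e^2$ and $\lesssim\omega(B')/\e^2$. Hence
$$
\sup_z\int_{2B}\frac{d\tilde\sigma(w)}{|w-z|}\cdot\sup_w\int_{B}\frac{d\tilde\omega(z)}{|w-z|}\lesssim\frac{\sigma(B')\omega(B')}{\e^2}\lesssim A^2,
$$
and \eqref{L} follows by Schur's test.

Now let $r>\e$. We may assume that $4B$ meets $Q_0$. There is a square $Q\subset Q_0$ with
$$
Q_0\cap4B\subset Q\subset16B .
$$
Indeed, take $Q_0$ itself if its side is at most $8r$, and a suitable subsquare of side $8r$ otherwise. Put $\mu=\chi_Q\sigma$. Then $\tilde\mu=\tilde\sigma$ on $2B$, so on $B$
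$$
|C^{\chi_{2B}\tilde\sigma}-C^{\tilde\mu}|\le\sigma(Q)/r .
$$
The restriction of $\tilde\omega$ to $B$ depends only on $\chi_Q\omega$. Using \eqref{S}, then \eqref{test}, Lemma \ref{poisson} and \eqref{tail}, we get
\begin{align*}
\int_B|C^{\chi_{2B}\tilde\sigma}|^2d\tilde\omega
&\lesssim\int_Q|C_\e^\mu|^2d\omega+\|P^\mu(\cdot,\e)\|_\omega^2+\frac{\sigma(Q)^2\omega(Q)}{r^2}\\
&\lesssim(T^2+A^2)\,\sigma(Q).
\end{align*}
Finally, $\sigma(Q)\le\tilde\sigma(17B)$. The dual condition is symmetric. Thus $N\lesssim A+T$.

\medskip

{\it Necessity.} This part is standard, and we include it for completeness. By duality, $T\le N$. Let $B=B(x,r)$. If $w\in B$ and $|z-x|\ge2r$, then $\operatorname{Re}\frac{x-z}{w-z}\ge\frac23$. So \eqref{main} with $f=\chi_B$ and $\e<r$ gives
\begin{equation}\label{far}
\sigma(B)\int_{|z-x|\ge2r}\frac{d\omega(z)}{|z-x|^2}\lesssim N^2 .
\end{equation}

For $\rho>0$, partition the plane into half-open squares $q$ of side $\rho/8$ with centers $x_q$. Put $R_q=\{\rho/2\le|z-x_q|\le3\rho\}$. These annuli have bounded overlap, and $\sigma(q)\omega(R_q)\lesssim N^2\rho^2$ by \eqref{far}. Therefore the $\sigma\times\omega$ measure of the set $\{(w,z)\in B\times B:\rho\le|z-w|<2\rho\}$ is at most
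$$
\sum_q\sigma(q\cap B)\,\omega(R_q\cap B)\lesssim N\rho\sqrt{\sigma(B)\omega(B)} .
$$
Since there are no common atoms, the diagonal has measure zero. Summing over $\rho=2^{-j}r$, $j\ge0$, we obtain $\sigma(B)\omega(B)\lesssim N^2r^2$.

Apply this to $2B$ and combine it with \eqref{far}. We get $\sigma(B)V(x,r)\lesssim N^2$ and, by symmetry, $\omega(B)U(x,r)\lesssim N^2$. Splitting the double sum below into the parts $i\le j$ and $j<i$, we conclude that
\begin{align*}
t^2UV&\asymp t^2\sum_{i,j}\frac{\sigma_i\omega_j}{r_i^2r_j^2}\\
&\lesssim\sum_i4^{-i}\big(\sigma(B_i)V(x,r_i)+\omega(B_i)U(x,r_i)\big)\lesssim N^2 .
\end{align*}
Hence $A\lesssim N$.
\end{proof}

\noindent{\bf Remark.} If $\sigma=\omega$, the condition $A<\infty$ means linear growth, and we recover the $T1$ theorem of \cite{NTV1,T}. If both measures lie on $\R$, we recover the theorem of \cite{LSSU,L}.

\section{Other kernels}\label{other}

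The exact identity \eqref{identity} is a feature of the Cauchy kernel. In this section we show that it survives, up to a controlled error, for any smooth kernel of the same order. No symmetry or homogeneity is required.

Let $k(z,w)$ be of class $C^4$ off the diagonal of $\C\times\C$, with
\begin{equation}\label{CZ}
|\nabla^jk(z,w)|\le|z-w|^{-1-j},\qquad0\le j\le4 .
\end{equation}
Define $N_k$ and $T_k$ as $N$ and $T$ were defined, with $k(z,w)$ in place of $1/(w-z)$. The transposed kernel is used in the second condition in \eqref{test}.

\begin{theorem}\label{general}
For any kernel satisfying \eqref{CZ} and any $\sigma,\omega$ we have $N_k\lesssim A+T_k$.
\end{theorem}

We will need a two weight estimate for the Riesz potential in $\R^4$. It belongs to the circle of results in \cite{P,SW}, but a direct proof is short.

\begin{lemma}\label{riesz}
For non-negative $h_1,h_2\in L^2(\R^4)$,
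$$
\iint\frac{\sqrt{V(X)U(X')}}{|X-X'|^3}\,h_1(X)h_2(X')\,dX\,dX'\lesssim A\|h_1\|_2\|h_2\|_2 .
$$
\end{lemma}

\begin{proof}
Put $R=t+t'+|X-X'|$. By \eqref{A} and \eqref{har},
$$
\sqrt{V(X)U(X')}\lesssim\frac AR\Big(\frac{t\,U(X')}{t'\,U(x,R)}\Big)^{1/2}\Big(\frac{t'\,V(X)}{t\,V(x',R)}\Big)^{1/2}.
$$
By the Cauchy--Schwarz inequality and symmetry, it is enough to show that for every $X\in\Omega$
$$
\int\frac{t\,U(X')}{t'\,U(x,R)}\,\frac{dX'}{R\,|X-X'|^3}\lesssim1 .
$$
Where $|X-X'|\le t/2$, the integrand is $\lesssim t^{-1}|X-X'|^{-3}$. On the shell $r/2<|X-X'|\le r$, with $r=2^jt$ and $j\ge0$, we have $R\asymp r$. By \eqref{box}, this shell contributes $\lesssim t/r$. The sum over $j$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The smoothing argument of Section \ref{sq} used only the bounds for the kernel and its first derivatives. So we may assume that $\sigma$ and $\omega$ have densities in $C_0^\infty$, and that \eqref{L} holds for $k$ and for its transpose with $L\lesssim A+T_k$. We must estimate
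$$
I=\iint k(z,w)f(w)g(z)\,d\sigma(w)\,d\omega(z).
$$

{\it Extension of the kernel.} Using smooth partitions of unity in $z$ and in $|z-w|$, write $k=\sum k_Q$. Here $Q$ runs over the dyadic squares and $\ell=\ell(Q)$ is the side length. The function $k_Q$ is supported where $z\in2Q$ and $\ell/2\le|z-w|\le2\ell$, and $|\nabla^jk_Q|\lesssim\ell^{-1-j}$ for $j\le4$. Take a smooth radial function $\eta$, supported in the unit disc and equal to $1$ near $0$, and put
$$
k_Q(X,X')=k_Q(x,x')\,\eta(y/\ell)\,\eta(y'/\ell).
$$
This function obeys the same bounds. It is supported in $\hat Q\times\hat Q$, where $\hat Q\subset\R^4$ is the ball of radius $5\ell$ about the center of $Q$.

Keep only the finitely many $Q$ for which $\ell\ge\ell_0$ and $k_Q$ does not vanish identically on $\supp\omega\times\supp\sigma$. Let $\kappa$ be the sum of these $k_Q$. Since the densities are bounded, Schur's test shows that replacing $k$ by $\kappa$ changes $I$ and $L$ by $O(\ell_0)$. Our estimates will be uniform in $\ell_0$, so we make this replacement and let $\ell_0\to0$ at the end.

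The kernel $\kappa$ and its transpose satisfy \eqref{ext}. Redefine
$$
a(X)=\int\kappa(X,w)\,d\sigma(w),\qquad a^*(X)=\int\kappa(z,X)\,d\omega(z).
$$
These functions belong to $C^4_0(\R^4)$. The proof of Lemma \ref{local} gives \eqref{K} with $K\lesssim A+L$. Lemmas \ref{LP}--\ref{divfree} used only \eqref{K} and the rough bounds for $a$ and $a^*$. Hence they remain valid, with the same definitions of $F,G,\beta,\beta^*,Z,Z^*$. As before, we assume that $f$ and $g$ have mean zero.

\medskip

{\it The approximate identity.} Put $m_Q=(4\pi^2)^{-2}\Delta_X\Delta_{X'}k_Q$, so that $|m_Q|\lesssim\ell^{-5}$. Then $I=\sum I_Q$, where
$$
I_Q=\iint m_Q(X,X')\,G(X)V(X)\,F(X')U(X')\,dX\,dX' .
$$
Define
\begin{align*}
\rho_Q(X)&=V(X)\int m_Q(X,X')U(X')\,dX'\\
&=-\frac{V(X)}{4\pi^2}\int\Delta_Xk_Q(X,w)\,d\sigma(w),
\end{align*}
and define $\rho_Q^*$ symmetrically. Both functions have the integral $\lambda_Q=\iint k_Q\,d\sigma\,d\omega$. Also $|\rho_Q|\lesssim\ell^{-3}\sigma(\hat Q)V$, and by Lemma \ref{para}
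\begin{equation}\label{rho}
2\pi^2\sum\rho_Q=-\tfrac12V\Delta a=-\dv Z,\qquad2\pi^2\sum\rho^*_Q=-\dv Z^* .
\end{equation}

Denote by $h_Q$ the mean of a function $h$ over $\hat Q$. Integration along segments gives the usual formula
\begin{equation}\label{rep}
h(X)-h_Q=\int_{\hat Q}\Gamma_Q(X,\xi)\cdot\nabla h(\xi)\,d\xi,\qquad|\Gamma_Q(X,\xi)|\lesssim|X-\xi|^{-3},
\end{equation}
for almost all $X\in\hat Q$. It applies to $F$, $G$ and $FG$, since their gradients are locally integrable and almost every segment misses the plane $\C$. Put $J_Q(\xi)=\int\Gamma_Q(X,\xi)\rho_Q(X)\,dX$ for $\xi\in\hat Q$ and $J_Q=0$ elsewhere. Define $J_Q^*$ from $\rho_Q^*$ in the same way. Then
\begin{equation}\label{J}
\begin{aligned}
\int h\rho_Q&=\lambda_Qh_Q+\int\nabla h\cdot J_Q,\\
\int h\rho^*_Q&=\lambda_Qh_Q+\int\nabla h\cdot J^*_Q .
\end{aligned}
\end{equation}

Since $V$ is superharmonic in $\R^4$,
\begin{equation}\label{sup}
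\int_{\hat Q}\frac{V(X)}{|X-\xi|^3}\,dX\lesssim\ell\,V(\xi),\qquad\xi\in\hat Q,
\end{equation}
and likewise for $U$. Thus $|J_Q|\lesssim\ell^{-2}\sigma(\hat Q)V$ and $|J^*_Q|\lesssim\ell^{-2}\omega(\hat Q)U$.

If two points $X,X'$ lie in $\hat Q$, then $\ell\ge|X-X'|/10$, and there are boundedly many such $Q$ of each size. In particular,
\begin{equation}\label{sum}
\sum_{Q:\,X\in\hat Q}\frac{\sigma(\hat Q)}{\ell^2}\lesssim U(X),\qquad\sum_{Q:\,X\in\hat Q}\frac{\omega(\hat Q)}{\ell^2}\lesssim V(X),
\end{equation}
so that $\sum(|J_Q|+|J_Q^*|)\lesssim UV$.

Let $\mathcal E_Q$ be the integral $I_Q$ with $F-F_Q$ and $G-G_Q$ in place of $F$ and $G$. By \eqref{J},
$$
I_Q=\mathcal E_Q+\lambda_QF_QG_Q+F_Q\int\nabla G\cdot J_Q+G_Q\int\nabla F\cdot J_Q^* .
$$
Subtracting \eqref{J} for $h=FG$, we obtain
\begin{multline}\label{err}
I_Q-\int FG\rho_Q-\int G\nabla F\cdot(J_Q^*-J_Q)
=\mathcal E_Q+\lambda_Q\big(F_QG_Q-(FG)_Q\big)\\
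+\int(F_Q-F)\nabla G\cdot J_Q+\int(G_Q-G)\nabla F\cdot J_Q^* .
\end{multline}

To estimate the right-hand side, put
$$
d\nu=V(X)|\nabla G(X)|\,U(X')|\nabla F(X')|\,dX\,dX' .
$$
By \eqref{rep} and \eqref{sup}, $|\mathcal E_Q|\lesssim\ell^{-3}\nu(\hat Q\times\hat Q)$. For the second term we use
$$
|\lambda_Q|\lesssim\frac{\sigma(\hat Q)\omega(\hat Q)}\ell\lesssim\ell^3\inf_{\hat Q}U\,\inf_{\hat Q}V .
$$
The difference $(FG)_Q-F_QG_Q$ is the mean of $(F-F_Q)(G-G_Q)$ over $\hat Q$. By \eqref{rep} and the identity $|X|^{-3}*|X|^{-3}=c|X|^{-2}$ in $\R^4$, the second term is
$$
\lesssim\frac1\ell\int_{\hat Q\times\hat Q}\frac{d\nu}{|X-X'|^2}.
$$
By \eqref{rep}, the third term is
$$
\lesssim\frac{\sigma(\hat Q)}{\ell^2}\iint_{\hat Q\times\hat Q}\frac{V(X)|\nabla G(X)|\,|\nabla F(X')|}{|X-X'|^3}\,dX\,dX',
$$
and the fourth is symmetric. Now sum over $Q$, using \eqref{sum} for the last two terms. By Lemma \ref{riesz} and \eqref{lp1}, the total is
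$$
\lesssim\int\frac{d\nu}{|X-X'|^3}\lesssim A\|f\|_\sigma\|g\|_\omega .
$$

Combining \eqref{err}, \eqref{rho} and \eqref{parts}, we see that \eqref{identity} holds up to an error $\lesssim A\|f\|_\sigma\|g\|_\omega$, now with
$$
Y=Z-Z^*+2\pi^2\sum(J_Q^*-J_Q).
$$

{\it The field $Y$.} By \eqref{J}, $\dv(J_Q^*-J_Q)=\rho_Q-\rho_Q^*$. Hence $\dv Y=0$ in $\Omega$ by \eqref{rho}. By \eqref{ext}, we again have $|\nabla a|\lesssim U$ and $|\nabla a^*|\lesssim V$. So $|Y|\lesssim UV$ will follow once we show that $|\nabla(\beta-\beta^*)|\lesssim UV$.

The function $\beta-\beta^*$ is the integral with respect to $d\sigma(w)\,d\omega(z)$ of
$$
D(X)=\frac{\kappa(z,w)-\kappa(X,w)}{|X-z|^2}-\frac{\kappa(z,w)-\kappa(z,X)}{|X-w|^2}.
$$
By symmetry we may assume that $r=|X-z|\le R=|X-w|$. We need $|\nabla D|\lesssim r^{-2}R^{-2}$.

Let $R\le2r$. The terms containing $\kappa(X,w)$ and $\kappa(z,X)$ have gradients $\lesssim r^{-4}$. For the remaining terms, note that $|\kappa(z,w)|\lesssim|z-w|^{-1}$ and
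$$
\big|\nabla\big(|X-z|^{-2}-|X-w|^{-2}\big)\big|\lesssim|z-w|\,r^{-4}.
$$

Let $R>2r$. Then the numerator of the first fraction is $\lesssim rR^{-2}$, and its gradient is $\lesssim R^{-2}$. The numerator of the second is $\lesssim r^{-1}$, and its gradient is $\lesssim r^{-2}$. In both cases $|\nabla D|\lesssim r^{-2}R^{-2}$.

Now \eqref{pp} and Lemma \ref{divfree} give $|I|\lesssim(A+K)\|f\|_\sigma\|g\|_\omega$, which proves the theorem.
\end{proof}

\begin{corollary}\label{line}
Let $k$ be a $C^4$ kernel off the diagonal of $\R\times\R$ satisfying \eqref{CZ}, and let $\sigma,\omega$ be measures on $\R$ whose Poisson integrals have a bounded product in the upper half-plane. The truncated operators with kernel $k$ are uniformly bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if the two testing conditions \eqref{test} hold for $k$ and its transpose on all closed intervals.
\end{corollary}

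\begin{proof}
Necessity is clear. For sufficiency, put $s=\operatorname{Re}(z-w)$ and extend the kernel by
$$
k(z,w)=k(\operatorname{Re}z,\operatorname{Re}w)\,\eta(\operatorname{Im}z/s)\,\eta(\operatorname{Im}w/s),
$$
with $k(z,w)=0$ when $s=0$. On the support of this function $|z-w|\asymp|s|$, so it satisfies \eqref{CZ} up to a constant factor. A square meets $\R$ in an interval or not at all. Finally, $P^\sigma(x,t)\le P^\sigma(\operatorname{Re}x,t')$ with $t'^2=t^2+(\operatorname{Im}x)^2$, and similarly for $\omega$. Hence $A<\infty$, and Theorem \ref{general} applies.
\end{proof}

\noindent{\bf Remark.} The order of the kernel enters through the estimate $|\nabla a|\lesssim U$. For a kernel of order $n$, the gradient decays like $|z-w|^{-n-1}$, while the tails in the corresponding Poisson condition decay like $|z-w|^{-2n}$. The exponents agree for $n=1$. For $n>1$ the gradient is no longer controlled by the potential, and our argument does not apply.

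\end{document}
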